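\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
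\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Eul}{\mathrm{Eul}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A duality theorem for the unstable $J$-map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55R15, 55R25, 55Q50, 55P43}
\keywords{$J$-homomorphism, spherical fibrations, vector bundles, Euler classes}

\begin{abstract}
We determine the homotopy-theoretic structure which distinguishes a vector bundle from a
spherical fibration.  Every coherent way of assigning pointed homotopy spheres to vector
spaces which takes sums to smash products and diagonals to diagonals has the form
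$V\mapsto S^{E\otimes V}$, and the space of natural transformations between two such
assignments is a Stiefel manifold.  The result is integral and unstable, and holds over
$\bR$, $\bC$ and $\bH$.  It identifies the $J$-map with the dual of the linearization of
finite sets.  Along the way we show that the $\bZ/\ell$-completions of $BU(n)$ and $BSp(n)$,
and the $\bZ/2$-completion of $BO(n)$, are spaces of coherently multiplicative Euler classes
in characteristic $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

The $J$-map replaces a vector bundle $E$ by its fiber-wise one-point compactification $S^E$,
regarded only as a fibration.  The Adams Conjecture \cite{Adams}, proved by Quillen
\cite{Quillen} and Sullivan \cite{Sul}, concerns what is forgotten in this process: after
completion, the $J$-map cannot distinguish a bundle from its Galois conjugates.  For complex
bundles, Friedlander \cite{F80}, \cite{F26} shows that this remains true with all the
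coherence of Whitney sum taken into account, both for spectra and, unstably, for
$\cF$-spaces; see also \cite{B-K}.

We answer the complementary question.  What must be added to a spherical fibration, in terms
of homotopy theory alone, to obtain a vector bundle?

Let $\bK$ be $\bR$, $\bC$ or $\bH$, and let $\cI$ be the topological category of finite
dimensional $\bK$-vector spaces and injective linear maps, with the operation of direct sum.
Let $\Sph$ be the $\infty$-category of pointed spaces homotopy equivalent to some $S^d$,
$d\geq 0$, with the operation of smash product.  Both have diagonal maps, $V\to V\oplus V$ and
$X\to X\wedge X$.  A \emph{sphere functor} is a symmetric monoidal functor $\cI\to\Sph$ which
is coherently compatible with diagonals (Definition \ref{defn:diag}).  Sphere functors form an
$\infty$-category $\Fun^\Delta(\cI,\Sph)$.  No point-set structure is retained on their
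values: $GL(V)$ acts on the value at $V$ only up to coherent homotopy, and nothing is assumed
about fixed points.

The principal result, proved as Theorem \ref{thm:main}, says that sphere functors are linear
in a unique way.

\begin{thm}
\label{thm:A}
Sending $E$ to the functor $V\mapsto S^{E\otimes_\bK V}$ is an equivalence of symmetric
monoidal $\infty$-categories
$$\cI\ \stackrel{\sim}{\longrightarrow}\ \Fun^\Delta(\cI,\Sph).$$
In particular, the automorphism space of the sphere functor $V\mapsto S^{\bK^n\otimes V}$ is
$O(n)$, $U(n)$ or $Sp(n)$, according as $\bK$ is $\bR$, $\bC$ or $\bH$.
\end{thm}

There is no completion, localization or stabilization in this statement.  Under the
equivalence, the $J$-map of $\cF$-spaces becomes evaluation at the vector space $\bK$.  In
families we obtain the answer to our question (Corollary \ref{cor:families}).

\begin{cor}
\label{cor:B}
Over any base space, isomorphism classes of $\bK$-vector bundles correspond bijectively to
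equivalence classes of sphere functors with values in pointed spherical fibrations.  A pointed
spherical fibration is equivalent to $S^E$ for a $\bK$-vector bundle $E$ if and only if it is
the value at $\bK$ of such a functor.
\end{cor}

Even the spheres are forced.  If we allow the value at $\bK$ to be any non-contractible simply
connected space of finite type, no further examples appear (Corollary \ref{cor:general-X}).

Theorem \ref{thm:A} rests on a result about characteristic classes.  An \emph{Euler system}
over a commutative ring $R$ is a symmetric monoidal functor $F$ from $\cI$ to invertible
complexes of $R$-modules.  The maps $F(0)\to F(V)$ assign to each vector bundle a cohomology
class, satisfying the Whitney formula with all higher homotopies.  A bundle $E$ gives a family
of Euler systems, with classes $e(E\otimes V)$.  For a line bundle $V$, this class is the
Chern or Stiefel--Whitney polynomial of $E$.  The next theorem, which is contained in Theorem
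\ref{thm:ell}, says that this coherent polynomial is a complete invariant after completion,
and that every coherent monic polynomial occurs.

\begin{thm}
\label{thm:C}
Let $\ell$ be a prime.  For $\bK=\bC$, the space of Euler systems over $\overline\bF_\ell$
whose value on the universal line bundle is a non-zero class of degree $2n$ is equivalent to
$BU(n)_\ell$.  For $\bK=\bR$, the space of Euler systems over $\overline\bF_2$ whose value on
the universal line bundle is a non-zero class of degree $n$ is equivalent to $BO(n)_2$.
\end{thm}

The proof has three steps.  First, commutative coalgebras form the cofree category with
diagonals.  Combined with Mandell's theorem \cite{Man01}, this shows that a functor to
$\bZ/\ell$-complete spheres which preserves diagonals is determined by its underlying functor
to chain complexes.  Second, Euler systems of rank $n$ are augmentations of the $E_\infty$-algebra of
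chains on the Thom spectrum $\bigvee_m BGL_m(\bK)^{-n\gamma_m}$.  The cochain algebra of
$BGL_n(\bK)$ (or of its oriented cover) is the quotient of this algebra by a regular
sequence of elements of non-negative degree, and augmentations do not see those of positive degree.
Third, we assemble the primes by an arithmetic square.

We mention the earlier work closest to ours.  Becker and Schultz \cite{B-S} studied linear
groups inside the spaces of self-maps of spheres which commute with scalars; this is the
information carried by a sphere functor on lines.  That the total Chern class is coherently
multiplicative was proved by Boyer, Lawson, Lima-Filho, Mann and Michelsohn \cite{BLLMM}, and
Carmeli and Luecke \cite{C-L} have used Euler classes to construct coherent characteristic
classes.  Theorem \ref{thm:C} goes in the opposite direction, from such classes back to
bundles.  In the stable setting, Carmeli computed the maps from $H\bZ$ to the Picard spectrum
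of the sphere \cite{Car1} and ruled out $J$-homomorphisms of higher chromatic height
\cite{Car2}.  Our use of cochain algebras together with the arithmetic square follows Sullivan
\cite{Sul} and Mandell \cite{Man06}.  Proposition \ref{prop:universal} adapts the description
of diagram spaces as modules found in \cite{MMSS}.

Section \ref{sec:diag} introduces categories with diagonals, and Section \ref{sec:chains}
expresses spheres in terms of chain coalgebras.  Euler systems are described in Section
\ref{sec:euler} and classified in Section \ref{sec:class}.  The theorems above are proved in
Section \ref{sec:main}.

\vskip .1in

Categories are $\infty$-categories unless called ordinary or topological, and large ones are
handled by enlarging the universe.  We write $\cS$ and $\cS_*$ for spaces and pointed spaces,
and $\cA^\simeq$ for the space of objects of $\cA$.  For an ordinary commutative ring $R$,
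$\Mod_R$ is its derived category and $\CAlg_R$ the category of $E_\infty$-$R$-algebras.  We
set $k_\ell=\overline\bF_\ell$ and $\bA=\widehat\bZ\otimes\bQ$, and write $Y_\ell$ for the
Bousfield--Kan $\bZ/\ell$-completion \cite{Bo-Kan}.  Finally,
$$c=\dim_\bR\bK,\qquad B_n=BGL_n(\bK),\qquad \cV=\cI^\simeq=\coprod_{n\geq 0}B_n .$$
For $\bK=\bH$ we use conjugation to form $E\otimes V=E\otimes_\bK V$, which is then a real
vector space.

\section{Categories with diagonals}
\label{sec:diag}

By \cite{GGN}, symmetric monoidal categories themselves form a closed symmetric monoidal
category.  The internal hom is the category $\Fun^\otimes(\cA,\cB)$ of symmetric monoidal
functors, with the pointwise product.  Limits and sifted colimits are computed on underlying
categories.

Let $\cD$ be the opposite of the category of finite sets and surjections, with the operation
of disjoint union.  For any symmetric monoidal $\cC$,
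$$T\cC\ =\ \Fun^\otimes(\cD,\cC)$$
is the category of non-counital $E_\infty$-coalgebras in $\cC$.  The cartesian product of
finite sets makes $\cD$ a commutative algebra among symmetric monoidal categories.

\begin{defn}
\label{defn:diag}
A \emph{category with diagonals} is a $\cD$-module.  For two categories with diagonals $\cA$
and $\cB$, we write $\Fun^\Delta(\cA,\cB)$ for the symmetric monoidal category of $\cD$-linear
functors, and say that these functors \emph{preserve diagonals}.
\end{defn}

Thus a finite set $I$ acts by $X\mapsto X^{\otimes I}$, and a surjection $J\to I$ acts by a
diagonal map $X^{\otimes I}\to X^{\otimes J}$.  A full symmetric monoidal subcategory of a
category with diagonals is stable under this action, so it is again a category with diagonals.

\begin{lemma}
\label{lem:formal}
Let $\cA$ be a category with diagonals.
\begin{enumerate}
\item For any symmetric monoidal $\cC$, the category $T\cC$ has diagonals, and forgetting
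coalgebra structures is an equivalence
$\Fun^\Delta(\cA,T\cC)\simeq\Fun^\otimes(\cA,\cC)$.
\item The functor $\Fun^\Delta(\cA,-)$ preserves limits and fully faithful functors.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) holds because $T\cC$ is the $\cD$-module coinduced from $\cC$.  For (2), write
$\Fun^\Delta(\cA,\cB)$ as the totalization of
$\Fun^\otimes(\cD^{\otimes\bullet}\otimes\cA,\cB)$.  Each term preserves limits and fully
faithful functors, and a limit of fully faithful functors is fully faithful.
\end{proof}

The inverse of the equivalence in (1) equips $F(X)$ with the coalgebra structure obtained by
applying $F$ to the diagonals of $X$.

\begin{construct}
\label{con:strict}
Let $\cA$ be an ordinary symmetric monoidal category with a monoidal natural transformation
$\delta:X\to X\otimes X$ which is coassociative and cocommutative.  Then $X\mapsto(X,\delta)$
is a symmetric monoidal section of the forgetful functor $T\cA\to\cA$.  Both resulting
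functors $\cA\to TT\cA$ send $X$ to $(X,\delta,\delta)$.  As the forgetful functors
$T^r\cA\to\cA$ are faithful, no further coherence needs to be supplied.  So $\cA$ is a
coalgebra for the comonad $T$, that is, a $\cD$-module.  For the same reason, if $\cA$ and
$\cB$ are of this kind, then $\Fun^\Delta(\cA,\cB)$ is the full subcategory of
$\Fun^\otimes(\cA,\cB)$ on the functors commuting with $\delta$.

Now let $\cA$ be a topological category with the same structure.  Taking singular
$r$-simplices of mapping spaces gives a simplicial object $\cA_\bullet$ of ordinary categories
with diagonals.  Its colimit is a category with diagonals whose underlying $\infty$-category
is the one presented by $\cA$.
\end{construct}

\begin{ex}
\label{ex:theta}
Construction \ref{con:strict} applies to $\cI$, and to the topological category $\mathcal T$ of
compactly generated pointed spaces admitting a CW structure, which presents $\cS_*$.  Hence
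$\cI$, $\cS_*$ and $\Sph$ are categories with diagonals.

Injective linear maps are proper, so $(E,V)\mapsto S^{E\otimes V}$ is a continuous functor.
It takes sums in either variable to smash products, and the diagonal of $V$ to the diagonal of
$S^{E\otimes V}$.  It therefore defines maps $\cI_r\otimes\cI_r\to\mathcal T_r$, natural in $r$
and $\cD$-linear in the second factor.  Passing to the colimit and taking the adjoint, we get
a symmetric monoidal functor
$$\Theta:\ \cI\ \longrightarrow\ \Fun^\Delta(\cI,\Sph).$$
\end{ex}

\section{Spheres and their chain coalgebras}
\label{sec:chains}

For a space $Y$ and a commutative ring $R$, set
$$Y(R)\ =\ \Map_{\CAlg_R}(C^*(Y;R),R).$$
Evaluation at points defines a map $Y\to Y(R)$.  We need the following known facts.

\begin{thm}
\label{thm:mandell}
Let $Y$ be a connected nilpotent space of finite type.
\begin{enumerate}
\item {\rm (Mandell \cite{Man01})} The map $Y\to Y(k_\ell)$ is the $\bZ/\ell$-completion.
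\item {\rm (Sullivan \cite{Sul77})} The map $Y\to Y(\bQ)$ is the rationalization.
\end{enumerate}
\end{thm}

\begin{ex}
\label{ex:rational}
Let $R$ be a $\bQ$-algebra and let $Y$ be as above.  If $H^*(Y;\bQ)$ is a free graded
commutative algebra on classes of degrees $d_i$, then $C^*(Y;R)$ is a free
$E_\infty$-algebra.  Evaluation on the generators gives $Y(R)\simeq\prod K(R,d_i)$.  If $b>0$
is even, the model $dy=x^2$ exhibits $S^b(R)$ as the fiber of the squaring map
$K(R,b)\to K(R,2b)$, and the Whitehead product $\pi_b\times\pi_b\to\pi_{2b-1}$ of this space
is $R$-bilinear.  In both cases $\pi_*Y(R)=\pi_*Y\otimes R$.

For every ring $R$, the space $S^0(R)$ is the discrete set of idempotents of $R$.
\end{ex}

Reduced chains define a symmetric monoidal functor $\cS_*\to\Mod_R$.  By Lemma
\ref{lem:formal}(1), it lifts to a functor
$$C_R:\ \cS_*\ \longrightarrow\ T\Mod_R$$
which preserves diagonals.  Let $\cP\subset\cS_*$ be the full subcategory consisting of the
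spheres and the contractible spaces.

\begin{lemma}
\label{lem:maps}
For $Y\in\cP$ we have $\Map(C_RS^a,C_RY)\simeq\Omega^aY(R)$, compatibly with the maps from
$\Omega^aY$.
\end{lemma}

\begin{proof}
Colimits of coalgebras are computed on underlying modules.  So $C_R$ sends the point to an
initial object and the square presenting $S^{a+1}$ as the suspension of $S^a$ to a pushout.
This reduces us to $a=0$.  The modules involved are dualizable, so we may pass to maps of
non-unital algebras $\widetilde C^*(Y;R)\to R$.  These are the same as maps of unital algebras
$C^*(Y;R)\to R$.
\end{proof}

\begin{construct}
\label{con:hat}
Mod $\ell$ homology equivalences are stable under smash products, so the localization of
$\cS_*$ at these maps is symmetric monoidal.  Let $\Sph_\ell\subset\cP_\ell$ be its full
subcategories on the objects of $\Sph\subset\cP$.  The mapping space from $S^a$ to $Y$ in
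$\cP_\ell$ is $\Omega^aY_\ell$.  The functor $C_{k_\ell}$ factors through the localization.
By Lemma \ref{lem:maps} and Theorem \ref{thm:mandell}(1), it gives a fully faithful symmetric
monoidal functor
$$\cP_\ell\ \hookrightarrow\ T\Mod_{k_\ell}.$$
We use this embedding to regard $\cP_\ell$ and $\Sph_\ell$ as categories with diagonals.  The
functor $\cP\to\cP_\ell$ then preserves diagonals.

Let $\widehat\cP\subset\prod_\ell\cP_\ell$ be the full subcategory on the essential image of
$\cP$.  The $\ell$-adically completed reduced chains form a symmetric monoidal functor on
$\cP_\ell$, with values $0$ and the shifts of $\bZ_\ell$.  Taking the product over $\ell$, we
obtain a symmetric monoidal functor
\begin{equation}
\label{eqn:zhat}
\widehat\cP\ \longrightarrow\ \Mod_{\widehat\bZ}
\end{equation}
whose restriction to $\cP$ is the functor of reduced $\widehat\bZ$-chains.  Extending scalars
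to $\bA$ and applying Lemma \ref{lem:formal}(1), we get a commutative square of categories
with diagonals
\begin{equation}
\label{eqn:square}
\xymatrix{
\cP\ar[r]\ar[d]_{C_\bQ} & \widehat\cP\ar[d]\\
T\Mod_\bQ\ar[r] & T\Mod_\bA .
}
\end{equation}
\end{construct}

We shall twice use the exact sequence
$$0\ \to\ \pi\ \to\ (\pi\otimes\widehat\bZ)\oplus(\pi\otimes\bQ)\ \to\ \pi\otimes\bA\ \to\ 0$$
for a finitely generated abelian group $\pi$.  We call it the \emph{arithmetic sequence}.

\begin{prop}
\label{prop:arith}
The functor $\cP\to\widehat\cP\times_{T\Mod_\bA}T\Mod_\bQ$ is fully faithful.
\end{prop}

\begin{proof}
We must show that (\ref{eqn:square}) gives a cartesian square of spaces of maps from $X$ to
$Y$, for all $X,Y\in\cP$.  This is clear if $X$ or $Y$ is a point.  The suspension squares of
spheres lie in $\cP$ and are pushouts in all four categories, so we may take $X=S^0$.  For
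$Y=S^b$ the square is then
$$\xymatrix{
Y\ar[r]\ar[d] & \prod_\ell Y_\ell\ar[d]^g\\
Y(\bQ)\ar[r] & Y(\bA).
}$$
If $b=0$, both vertical maps are bijections, since an idempotent of $\bA$ is a choice of $0$
or $1$ at each prime.

Let $b>0$.  By the arithmetic sequence, it suffices to see that $g$ induces the canonical map
$\pi_iY\otimes\widehat\bZ\to\pi_iY\otimes\bA$.  The target vanishes unless $i=b$, or $b$ is
even and $i=2b-1$.  The group $\pi_bY(\bA)=\bA$ is detected on underlying modules, so for
$i=b$ the claim follows from the definition of (\ref{eqn:zhat}).  In the remaining case, let
$\iota$ generate $\pi_bY$.  The Whitehead products $[\alpha\iota,\iota]=\alpha[\iota,\iota]$
with $\alpha\in\widehat\bZ$ form a subgroup of finite index in
$\pi_{2b-1}Y\otimes\widehat\bZ$.  On this subgroup $g_*$ is the canonical map, by naturality
of Whitehead products and Example \ref{ex:rational}.  Since the target is torsion free, the
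two maps agree.
\end{proof}

\section{Euler systems}
\label{sec:euler}

We first show that a symmetric monoidal functor on $\cI$ amounts to its restriction to $\cV$
together with its values on the maps $0\to V$.

\begin{prop}
\label{prop:universal}
Let $\cC$ be a presentably symmetric monoidal category.  Restriction to $\cV$, together with
the maps $0\to V$, gives a symmetric monoidal equivalence
$$\Fun^\otimes(\cI^{op},\cC)\ \simeq\ \Fun^\otimes(\cV^{op},\cC)_{/\one},$$
natural in $\cC$.  The space of extensions to $\cI^{op}$ of a given
$L\in\Fun^\otimes(\cV^{op},\cC)$ is the space of maps of commutative algebras
$\colim L\to\one$.
\end{prop}

\begin{proof}
Give $\Fun(\cV,\cS)$ and $\Fun(\cI,\cS)$ the Day convolution products.  Left Kan extension
$i_!$ along $i:\cV\to\cI$ is symmetric monoidal.  The unit $\cI(0,-)$ of $\Fun(\cI,\cS)$ is
terminal, so $Z=i^*\cI(0,-)$ is the terminal commutative algebra in $\Fun(\cV,\cS)$.  Base
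change along the counit $i_!Z\to\cI(0,-)$ gives a colimit preserving symmetric monoidal
functor
\begin{equation}
\label{eqn:modules}
\Mod_Z(\Fun(\cV,\cS))\ \longrightarrow\ \Fun(\cI,\cS),
\end{equation}
which sends $Z_V=Z\otimes\cV(V,-)$ to $\cI(V,-)$.

The $Z_V$ corepresent the evaluation functors, which preserve colimits and are jointly
conservative.  So the source of (\ref{eqn:modules}) is the category of presheaves on its full
subcategory of the $Z_V$.  The space $\Map(Z_W,Z_V)=Z_V(W)$ is the space of pairs consisting of
an injection $V\to W$ and a complement to its image.  The complements form an affine space, so
$Z_V(W)\to\cI(V,W)$ is an equivalence.  Hence (\ref{eqn:modules}) is an equivalence.

Symmetric monoidal functors $\cI^{op}\to\cC$ are the same as colimit preserving symmetric
monoidal functors $\Fun(\cI,\cS)\to\cC$, and likewise for $\cV$.  Let $L_!$ be the functor
corresponding to $L$.  By the universal property of module categories \cite[\S4.8.5]{HA},
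its extensions to $\Mod_Z(\Fun(\cV,\cS))$ are the maps of commutative algebras
$L_!Z=\colim L\to\one$.  By the universal property of Thom algebras \cite[\S2]{AC-B}, these are
the monoidal natural transformations $L\to\one$.  The counit of $i_!$ is assembled from the
maps $0\to V$, so this correspondence is the one in the statement.

We have proved that the functor in the statement is an equivalence on spaces of objects.
Replacing $\cC$ by $\Fun(\Delta^1,\cC)$ shows that it is an equivalence on spaces of arrows.
It is symmetric monoidal because all products are formed pointwise.
\end{proof}

\begin{defn}
\label{defn:euler}
An \emph{Euler system} over $R$ is a symmetric monoidal functor $F:\cI\to\Mod_R$ such that
$F(\bK)$ is invertible.  These form a full subcategory
$\Eul(R)\subset\Fun^\otimes(\cI,\Mod_R)$.  For a vector bundle $V$ over a space $X$, the map
$F(0)\to F(V)$ of local systems is a class $e_F(V)\in H^0(X;F(V))$.

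The \emph{standard system} of rank $n$ is $F_n(V)=\widetilde C_*(S^{\bK^n\otimes V};R)$.
\end{defn}

The class $e_F(V)$ is multiplicative both in $V$ and in $F$.  For the standard system it is
the usual Euler class of $V^{\oplus n}$.  Note that $F_n\otimes F_{n'}=F_{n+n'}$.

Let $\cL\subset\Fun^\otimes(\cV,\Mod_R)$ be the full subcategory of functors with invertible
values.  Dualizing the values of an Euler system and applying Proposition
\ref{prop:universal}, we find that $\Eul(R)\simeq\cL_{\one/}$.

A \emph{framing} of rank $n$ of an Euler system $F$ is an equivalence
$F(\bK)\simeq F_n(\bK)=R[cn]$.  The space $\Eul^{fr}_n(R)$ of framed systems is an
$R^\times$-covering of a union of components of $\Eul(R)^\simeq$.  Let $\gamma_m$ be the
universal bundle on $B_m$, and set
$$A_n\ =\ \colim_{\cV}F_n^{-1}\ =\ R\otimes\bigvee_{m\geq0}B_m^{-n\gamma_m}\ \in\ \CAlg_R .$$

\begin{lemma}
\label{lem:framed}
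A framing extends uniquely to an equivalence $F|_\cV\simeq F_n|_\cV$.  There is an equivalence
$\Eul_n^{fr}(R)\simeq\Map_{\CAlg_R}(A_n,R)$, natural in $R$.
\end{lemma}

\begin{proof}
The space $\cL^\simeq$ is the space of maps of spectra from the group completion of $\cV$
(namely $ko$, $ku$ or $ksp$) to the Picard spectrum of $R$.  The latter has homotopy only in
degrees $0$ and $1$.  The map from the sphere spectrum to the group completion given by
$\bK$ is bijective on $\pi_0$ and surjective on $\pi_1$.  Hence evaluation at $\bK$ identifies
$\cL^\simeq$ with a union of components of $\Pic(R)$.  This is the first assertion, and the
second follows from Proposition \ref{prop:universal}.
\end{proof}

\begin{notation}
\label{note:cases}
From here to the end of Section \ref{sec:class}, $R$ is either some $k_\ell$ or a non-zero
$\bQ$-algebra.  We define a group $G$ and an integer $w$ as follows.
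\begin{itemize}
\item Case I: $\bK\neq\bR$, or $R=k_2$.  Set $G=GL_1(\bK)$ and $w=1$.
\item Case II: $\bK=\bR$ and $2$ is invertible in $R$.  Set $G=SO(2)$ and $w=2$.
\end{itemize}
Let $\Lambda$ be the universal bundle over $BG$, of rank $w$ over $\bK$.  In both cases
$H^*(BG;R)=R[t]$, where $t$ is the Euler class of $\Lambda$ and has degree $wc$.  We write
$\mu_w(R)$ for the group of $u\in R$ with $u^w=1$.
\end{notation}

If $F(\bK)\simeq R[d]$, then $e_F(\Lambda)$ lies in a group isomorphic to $H^{wd}(BG;R)$.  It
therefore vanishes unless $d=cn$ with $n\geq0$.  If $F$ is framed of rank $n$, this group is
freely generated by $e_{F_n}(\Lambda)=t^n$, and we define $\lambda(F)\in R$ by
$$e_F(\Lambda)\ =\ \lambda(F)\,e_{F_n}(\Lambda).$$
The invariant $\lambda$ is multiplicative in $F$.  Changing the framing by $u\in R^\times$
multiplies it by $u^w$.

\begin{defn}
\label{defn:regular}
An Euler system is \emph{regular of rank $n$} if it has a framing of rank $n\geq 0$ with
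$\lambda=1$.  Let $\cE(R)\subset\Eul(R)$ be the full subcategory of regular systems, and
$\cE_n(R)\subset\cE(R)^\simeq$ the space of those of rank $n$.
\end{defn}

Over $k_\ell$ every unit is a $w$-th power, so $F$ is regular exactly when
$e_F(\Lambda)\neq0$.

\begin{prop}
\label{prop:regular}
Let $F$ be an Euler system over $k_\ell$.  If the coalgebra $F(\bK)$ is equivalent to
$C_{k_\ell}S^d$ for some $d\geq 0$, then $F$ is regular.
\end{prop}

\begin{proof}
Consider the $\ell$-fold comultiplication $F(\bK)\to F(\bK)^{\otimes\ell}$ as a map of local
systems on $B\bZ/\ell$.  By hypothesis it is the map on chains induced by the diagonal
$S^d\to(S^d)^{\wedge\ell}$.  This is the Euler class of $d$ copies of the reduced real regular
representation, which is non-zero in $H^{d(\ell-1)}(B\bZ/\ell;k_\ell)$.

The comultiplication is also the image under $F$ of the diagonal
$\bK\to\bK^\ell=\bK\oplus\bar\rho$, where $\bar\rho$ is the reduced regular representation over
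$\bK$.  So it is the product of the identity of $F(\bK)$ with $e_F(\bar\rho)$, and
$e_F(\bar\rho)\neq0$.  In both cases of Notation \ref{note:cases}, $\bar\rho$ is a non-empty sum
of representations pulled back from $\Lambda$.  Hence $e_F(\Lambda)\neq0$.
\end{proof}

The next notion allows us to pass from objects to morphisms.

\begin{defn}
A symmetric monoidal category $\cA$ is \emph{complemented} if its unit is initial and the map
$$\cA^\simeq\times\cA^\simeq\to\Fun(\Delta^1,\cA)^\simeq,\qquad (X,W)\mapsto(X\to X\otimes W),$$
is an equivalence.
\end{defn}

Limits of complemented categories are complemented.  A symmetric monoidal functor between
complemented categories which is an equivalence on spaces of objects is also one on spaces of
arrows, and so is an equivalence of categories.

\begin{lemma}
\label{lem:complemented}
The categories $\cI$ and $\cE(R)$ are complemented.
\end{lemma}

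\begin{proof}
For $\cI$, this again says that the complements of a subspace form a contractible space.
Every object of $\cL$ is invertible.  So an arrow $\one\to L\to L'$ of
$\Eul(R)\simeq\cL_{\one/}$ amounts to the two objects $\one\to L$ and
$\one\to L^{-1}\otimes L'$, and $\Eul(R)$ is complemented.

It remains to see that $W$ is regular if $F$ and $F\otimes W$ are.  Choose framings of these two
with $\lambda=1$.  They give an equivalence $W(\bK)\simeq R[cn]$ for some integer $n$.  Since
$e_F(\Lambda)e_W(\Lambda)\neq0$, we have $n\geq0$.  Multiplicativity then gives $\lambda(W)=1$.
\end{proof}

\section{The classification of regular Euler systems}
\label{sec:class}

\begin{lemma}
\label{lem:koszul}
Let $A\to A'$ be a map in $\CAlg_R$ which identifies $\pi_*A'$ with the quotient of $\pi_*A$
by a regular sequence $x_0,x_1,\dots$, where $x_0$ has degree $0$ and all other $x_i$ have
positive degree.  Then
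$$\Map_{\CAlg_R}(A',R)\ \longrightarrow\ \Map_{\CAlg_R}(A,R)$$
is an equivalence onto the union of the components of those $f$ with $f(x_0)=0$.
\end{lemma}

\begin{proof}
Let $A/x_i$ be the cofiber of multiplication by $x_i$.  Extend the unit $A\to A'$ to
$A$-module maps $A/x_i\to A'$ and multiply these together.  By regularity, the resulting map
$$\colim_r\ A/x_0\otimes_A\cdots\otimes_AA/x_r\ \longrightarrow\ A'$$
is an equivalence.

Fix $f:A\to R$.  For $i>0$ we have $f(x_i)=0$ by degree, so that
$A/x_i\otimes_AR\simeq R\oplus R[|x_i|+1]$.  Hence $A'\otimes_AR$ is connective, with
$\pi_0=R/f(x_0)$.  The fiber over $f$ of the map in question is
$\Map_{\CAlg_R}(A'\otimes_AR,R)$.  As $R$ is discrete, this is the set of $R$-algebra
homomorphisms $R/f(x_0)\to R$.  It is a point if $f(x_0)=0$, and is empty otherwise.
\end{proof}

Set $\widetilde B_n=B_n$ in Case I.  In Case II, let $\widetilde B_n$ be the orientation double
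cover of $B_n$; this is $BSO(n)$ for $n>0$ and two points for $n=0$.  The universal bundle $E$
over $\widetilde B_n$ is $R$-oriented.  So the systems
$V\mapsto\widetilde C_*(S^{E\otimes V};R)$ define a map $\widetilde B_n\to\Eul_n^{fr}(R)$.  By
Lemma \ref{lem:framed}, it is adjoint to a map of $E_\infty$-algebras
$$\phi:\ A_n\ \longrightarrow\ C^*(\widetilde B_n;R).$$
On the summand indexed by $m$, the map $\pi_*\phi$ is the slant product with the Euler class of
$E\otimes\gamma_m$ over $\widetilde B_n\times B_m$.

Let $b_j\in\pi_{wc(j-n)}A_n$ be the image, under the Thom isomorphism and the map $BG\to B_w$,
of the homology class dual to $t^j$.  A framed system $F$, viewed as a map $A_n\to R$, sends
$b_n$ to $\lambda(F)$.

\begin{prop}
\label{prop:homology}
The map $\pi_*\phi$ is surjective.  Its kernel is generated by the regular sequence consisting
of $b_n-1$ and the $b_j$ with $j>n$ and $j\equiv n \pmod w$.
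\end{prop}

\begin{proof}
In Case I, the splitting principle identifies $H^*(B_m;R)$ with the symmetric tensors in
$R[t]^{\otimes m}$.  Dually,
$$\pi_*A_n=R[b_0,b_1,b_2,\dots].$$
The Euler class of $E\otimes\Lambda$ is $t^n+z_1t^{n-1}+\cdots+z_n$, where the $z_i$ are, up to
sign, the Stiefel--Whitney, Chern or symplectic Pontryagin classes of $E$.  So $\phi$ sends
$b_j$ to $z_{n-j}$ for $j<n$, to $1$ for $j=n$, and to $0$ for $j>n$.  The assertion follows
because $H^*(B_n;R)=R[z_1,\dots,z_n]$.

In Case II, $\pi_*A_n$ is the sum of the shifted homology groups of the $BO(m)$ with
coefficients twisted by $\det^n$.  The $b_j$ with $j\equiv n \pmod 2$ form a basis of the
summand for $m=2$.  The twisted cohomology of $BO(2r)$ is $R[p_1,\dots,p_r]$ for $n$ even, and
the free module over this ring on the Euler class for $n$ odd.  In either case, restriction
to $BO(2)^r$ identifies it with the symmetric tensors.  The twisted homology of $BO(2r+1)$
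agrees with that of $BO(2r)$ for $n$ even, and vanishes for $n$ odd.  Therefore
$$\pi_*A_n=
\begin{cases}
R[b_1,b_3,b_5,\dots] & \text{for $n$ odd},\\
R[a,b_2,b_4,\dots],\quad b_0=a^2, & \text{for $n$ even},
\end{cases}$$
where $a\in\pi_{-n}A_n$ is the class of a point of $BO(1)$.

Regard $\Lambda$ as a complex line bundle.  The Euler class of $E\otimes_\bR\Lambda$ is then
$\sum_jc_{n-j}(E\otimes\bC)\,t^j$.  So $\phi$ sends $b_j$ to $\pm p_{(n-j)/2}(E)$ for $j<n$, to
$1$ for $j=n$, and to $0$ for $j>n$.  It sends $a$ to the Euler class of $E$.  For $n>0$, the
generators of negative degree thus map to a system of polynomial generators of
$H^*(BSO(n);R)$.  For $n=0$, the map $R[a]/(a^2-1)\to R\times R$ sends $a$ to $(1,-1)$ and is an
isomorphism.
\end{proof}

\begin{thm}
\label{thm:classify}
The space of framed Euler systems of rank $n$ with $\lambda=1$ is equivalent to
$\widetilde B_n(R)$, compatibly with the maps from $\widetilde B_n$.  Consequently
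$$\cE_n(R)\ \simeq\ \widetilde B_n(R)_{h\mu_w(R)} .$$
\end{thm}

\begin{proof}
The first assertion combines Lemma \ref{lem:framed}, Lemma \ref{lem:koszul} and Proposition
\ref{prop:homology}.  The second follows because the framings with $\lambda=1$ of a regular
system form a $\mu_w(R)$-torsor.
\end{proof}

\begin{cor}
\label{cor:homotopy}
The space $\cE_n(R)$ is connected, and it is contractible for $n=0$.  For $n>0$, the map
$B_n\to\cE_n(R)$ given by $\Theta$ has the following properties.
\begin{enumerate}
\item For $R=k_\ell$, it is bijective on $\pi_1$ and identifies $\pi_i\cE_n(k_\ell)$ with
$\pi_iB_n\otimes\bZ_\ell$ for $i\geq2$.  In Case I it is the $\bZ/\ell$-completion.
\item For a $\bQ$-algebra $R$, the action on $F_n(\bK)$ identifies $\pi_1\cE_n(R)$ with
$\mu_w(R)$.  For $i\geq2$, the map identifies $\pi_i\cE_n(R)$ with $\pi_iB_n\otimes R$.  The
homomorphisms $\pi_i\cE_n(R)\to R$ given by evaluation on the classes $b_j$ and $a$ of degree
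$-i$ are jointly injective.
\end{enumerate}
\end{cor}

\begin{proof}
For $n=0$, the space $\widetilde B_0(R)$ is a $\mu_w(R)$-torsor.  Let $n>0$.  Unless $\bK=\bR$
and $R=k_2$, the space $\widetilde B_n$ is simply connected.  The assertions then follow from
Theorem \ref{thm:classify}, Theorem \ref{thm:mandell} and Example \ref{ex:rational}.  Here we
use that in Case II a reflection acts on $F_n(\bR)$ by $-1$.

In the remaining case, $H^*(BO(n);k_2)$ is free over $k_2[w_1]$.  Hence
$$C^*(BSO(n);k_2)\ \simeq\ C^*(BO(n);k_2)\otimes_{C^*(BO(1);k_2)}k_2 .$$
Mapping to $k_2$ and applying Theorem \ref{thm:mandell} gives a fiber sequence
$BSO(n)_2\to BO(n)(k_2)\to BO(1)$.  A $2$-group acts nilpotently on mod $2$ homology, so
the fibre lemma \cite[II.5.1]{Bo-Kan} identifies the middle term with $BO(n)_2$.
\end{proof}

\section{The duality theorem}
\label{sec:main}

We first treat one prime at a time.

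\begin{thm}
\label{thm:ell}
Taking reduced chains is an equivalence
$$\Fun^\Delta(\cI,\Sph_\ell)\ \simeq\ \cE(k_\ell).$$
The space of objects of rank $n$ is $BU(n)_\ell$ for $\bK=\bC$ and $BSp(n)_\ell$ for $\bK=\bH$.
For $\bK=\bR$ it is $BO(n)_2$ if $\ell=2$, and the fiber-wise $\bZ/\ell$-completion of
$BO(n)\to BO(1)$ if $\ell$ is odd.
\end{thm}

\begin{proof}
By Construction \ref{con:hat} and Lemma \ref{lem:formal}, the functor
$$\Fun^\Delta(\cI,\Sph_\ell)\ \to\ \Fun^\Delta(\cI,T\Mod_{k_\ell})\ \simeq\
\Fun^\otimes(\cI,\Mod_{k_\ell})$$
is fully faithful.  Its image consists of regular Euler systems by Proposition
\ref{prop:regular}.  The image contains the standard systems, and hence every regular system,
because each $\cE_n(k_\ell)$ is connected.  The remaining assertions are given by Theorem
\ref{thm:classify} and Corollary \ref{cor:homotopy}.
\end{proof}

Since regularity over $k_\ell$ means that $e_F(\Lambda)\neq0$, this proves Theorem
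\ref{thm:C}.  We now prove Theorem \ref{thm:A}.

\begin{thm}
\label{thm:main}
For $\bK=\bR$, $\bC$ or $\bH$, the functor $\Theta:\cI\to\Fun^\Delta(\cI,\Sph)$ is an
equivalence of symmetric monoidal categories.
\end{thm}

\begin{proof}
By Proposition \ref{prop:arith} and Lemma \ref{lem:formal}, the functor
\begin{equation}
\label{eqn:embed}
\Fun^\Delta(\cI,\Sph)\ \longrightarrow\
\Fun^\Delta(\cI,\widehat\cP)\times_{\Fun^\otimes(\cI,\Mod_\bA)}\Fun^\otimes(\cI,\Mod_\bQ)
\end{equation}
is fully faithful.  Let $\widehat\cE\subset\prod_\ell\cE(k_\ell)$ be the full subcategory of
families whose rank is independent of $\ell$.  Its space of objects of rank $n$ is
$\widehat\cE_n=\prod_\ell\cE_n(k_\ell)$.  This space is connected and contains the image of
$\Theta(\bK^n)$.  So $\widehat\cE$ is a full subcategory of $\Fun^\Delta(\cI,\widehat\cP)$, and
it maps to $\cE(\bA)$.  Set
$$\cK\ =\ \widehat\cE\times_{\cE(\bA)}\cE(\bQ).$$

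We first check that (\ref{eqn:embed}) takes values in $\cK$.  Consider a sphere functor with
value $S^d$ at $\bK$.  By Proposition \ref{prop:regular}, its Euler system over each $k_\ell$ is
regular, of rank $n=d/c$.  Hence its Euler system over $\bA$ is regular.  Choose a framing of its
Euler system over $\bQ$.  The resulting $\lambda\in\bQ$ is then the $w$-th power of a unit of
$\bA$.  A non-zero rational number which is a square in every $\bQ_\ell$ is a square in $\bQ$,
so the system over $\bQ$ is regular as well.

It now suffices to prove that the composite $\cI\to\cK$ is an equivalence.  Both categories
are complemented by Lemma \ref{lem:complemented}; for $\widehat\cE$ we use that ranks add.  So
we need only show that the square of connected spaces
$$\xymatrix{
B_n\ar[r]\ar[d] & \widehat\cE_n\ar[d]^g\\
\cE_n(\bQ)\ar[r] & \cE_n(\bA)
}$$
is cartesian for every $n$.  For $n=0$ all four spaces are contractible.  Let $n>0$; the
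homotopy groups are given by Corollary \ref{cor:homotopy}.

We claim that both vertical maps are bijective on $\pi_1$.  These groups vanish unless
$\bK=\bR$.  In that case the left map is the isomorphism $\pi_0O(n)\to\{\pm1\}$.  On the right,
$\pi_1\widehat\cE_n=\prod_\ell\pi_0O(n)$.  By the definition of (\ref{eqn:zhat}), an element of
this product acts on $F_n(\bR)=\widehat\bZ[n]$ by the unit whose $\ell$-adic component is the
determinant of its $\ell$-th coordinate.  This is a bijection onto
$\mu_2(\bA)=\prod_\ell\{\pm1\}$.

Let $i\geq2$ and $\pi=\pi_iB_n$.  We claim that
$g_*:\pi\otimes\widehat\bZ\to\pi\otimes\bA$ is the canonical map.  The two maps agree on $\pi$
because the square commutes.  Compose each of them with one of the evaluation homomorphisms
$\pi\otimes\bA\to\bA$ of Corollary \ref{cor:homotopy}(2).  Both composites take values in
$\widehat\bZ$: the classes $b_j$ and $a$ are defined over $\bZ$, the map $g$ factors through
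$\Eul(\widehat\bZ)$, and Lemma \ref{lem:framed} is natural in $R$.  The difference of the
composites is thus a homomorphism from the divisible group $\pi\otimes(\widehat\bZ/\bZ)$ to
$\widehat\bZ$, and so is zero.  As the evaluation homomorphisms are jointly injective, the
claim follows.

The arithmetic sequence for the groups $\pi_iB_n$ now shows that the square is cartesian.
\end{proof}

\begin{cor}
\label{cor:families}
Let $X$ be a space.
\begin{enumerate}
\item The space $\Map(X,\cV)$ of $\bK$-vector bundles over $X$ is equivalent to the space of
diagonal preserving functors from $\cI$ to the category $\Fun(X,\Sph)$ of pointed spherical
fibrations over $X$.
\item The unstable $J$-map of $\cF$-spaces (equivalently, of $E_\infty$-spaces)
$$\coprod_nBGL_n(\bK)\ \longrightarrow\ \coprod_nB\Aut_*(S^{cn})$$
is identified with evaluation at $\bK$ on $\Fun^\Delta(\cI,\Sph)^\simeq$.  In particular,
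$\Aut_*(S^{cn})/GL_n(\bK)$ is the space of sphere functors $F$ equipped with an equivalence
$F(\bK)\simeq S^{cn}$.
\end{enumerate}
\end{cor}

\begin{proof}
Lemma \ref{lem:formal}(2) gives
$\Fun^\Delta(\cI,\Fun(X,\Sph))\simeq\Fun(X,\Fun^\Delta(\cI,\Sph))$, so (1) follows from Theorem
\ref{thm:main}.  For (2), the composite of $\Theta$ with evaluation at $\bK$ is the symmetric
monoidal functor $E\mapsto S^E$.
\end{proof}

Friedlander's classification theorems \cite{F26} allow the smash powers of an arbitrary
connected space as fibers.  In our setting this generality yields nothing further.

\begin{cor}
\label{cor:general-X}
Let $F\in\Fun^\Delta(\cI,\cS_*)$.  Assume that $F(\bK)$ is simply connected, of finite type, and
not contractible.  Then $F\simeq\Theta(\bK^n)$ for a unique $n$.
\end{cor}

\begin{proof}
In $GL_2(\bK)$, the transposition of coordinates is joined by a path to
$\operatorname{diag}(-1,1)$.  Let $H$ be the reduced homology of $F(\bK)$ with coefficients in a
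field, and let $\sigma$ be the automorphism of $H$ induced by $-1$.  The path gives
$\pm y\otimes x=\sigma x\otimes y$ for all homogeneous $x,y\in H$, so that $\dim H\leq1$.

This holds for every field, so the reduced integral homology of $F(\bK)$ is torsion free of
total rank at most one.  Hence $F(\bK)$ is a homotopy sphere.  Thus $F$ takes values in $\Sph$,
and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
The compatibility with diagonals cannot be omitted.  For $n>0$, modify $\Theta(\bK^n)$ by
sending every non-invertible injection to the constant map.  The result is still a symmetric
monoidal functor $\cI\to\Sph$.  Its Euler class on $\Lambda$ vanishes, so it is not equivalent
to any $\Theta(E)$.
\end{remark}

\begin{remark}
Write $\cA^\vee=\Fun^\Delta(\cA,\Sph)$.  Then $\cD^\vee=\Sph$, and Theorem \ref{thm:main} says
that $\cI^\vee=\cI$.  The $J$-map is the dual of the linearization functor $\cD\to\cI$,
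$I\mapsto\bK^I$.  As this formulation makes clear, the theorem is a self-duality and not a
construction of the classical groups from homotopy theory alone: the group $GL_n(\bK)$ is
recovered using the homotopy types of all the $GL_m(\bK)$ together.  We do not know whether
$PL$ or topological bundles admit a comparable description.
\end{remark}

\end{document}
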